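\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\title{Marked Length Spectrum Rigidity for Graph Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that closed nonpositively curved graph manifolds of every dimension $n\geq 3$ are marked length spectrum rigid. That is, if a closed nonpositively curved manifold has a finite cover glued from products of surfaces and tori, then the lengths of its closed geodesics, indexed by homotopy classes, determine it among all closed nonpositively curved manifolds. Our theorem strengthens Croke's result that three-dimensional nonpositively curved graph manifolds are determined by their geodesic flows, and extends that result to all dimensions.
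\end{abstract}

\section{Introduction}

The fundamental group of a closed nonpositively curved manifold determines its homotopy type, but it rarely determines the metric. Outside the setting of locally symmetric spaces, a nonpositively curved metric typically belongs to an infinite-dimensional family of such metrics. To tell the members of the family apart, one attaches a number to each element of the group.

\begin{definition}[Marked length spectrum]
The \textit{marked length spectrum} of a closed nonpositively curved manifold $M$ with universal cover $X$ is the function
$$\ell:\pi_1(M)\to[0,\infty),\qquad \ell(\gamma)=\min_{x\in X}d(x,\gamma x).$$
\end{definition}

For $\gamma\neq1$, the number $\ell(\gamma)$ is the common length of the closed geodesics in the free homotopy class of $\gamma$. We call $M$ \textit{marked length spectrum rigid} if every length-preserving isomorphism from $\pi_1(M)$ to the fundamental group of a closed nonpositively curved manifold is induced by an isometry. All Riemannian metrics in this paper are smooth.

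We will study manifolds that are assembled from surfaces in the following way.

\begin{definition}[Graph manifold]\label{def:graph}
Let $n\geq3$. A \textit{piece} is a product $\Sigma\times T^{n-2}$, where $\Sigma$ is a compact connected orientable surface with nonempty boundary and $\chi(\Sigma)<0$. A closed connected $n$-manifold is a \textit{split graph manifold} if:
\begin{enumerate}
\item it is obtained from finitely many pieces by identifying their boundary tori in pairs;
\item on each gluing torus, the two subgroups $\pi_1(T^{n-2})$ coming from the two sides are different.
\end{enumerate}
A \textit{graph manifold} is a closed manifold which is finitely covered by a split graph manifold.
\end{definition}

In dimension three, this class contains every non-geometric closed graph manifold in the usual sense \cite{KL98}. It therefore contains every closed nonpositively curved three-manifold of rank one whose geometric decomposition has no hyperbolic part. In higher dimensions, the split manifolds are known as generalized graph manifolds. See \cite{Leeb95,Sve04} for the question of which of them admit nonpositively curved metrics. Rank one examples exist in every dimension: following Gromov \cite{Gro78}, give the surfaces flat collars and glue by permutations of the circle factors, so that no circle is a fiber of all the pieces. The metrics on the surfaces can then be varied freely wherever their curvature is negative. Our main result is the following:

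\begin{theorem}\label{main}
Let $M_1$ and $M_2$ be closed nonpositively curved manifolds, and suppose that $M_1$ is a graph manifold of dimension $n\geq3$. Then every isomorphism $\pi_1(M_1)\to\pi_1(M_2)$ that preserves the marked length spectrum is induced by an isometry $M_1\to M_2$.
\end{theorem}

\begin{corollary}\label{conj}
Let $M_1$ and $M_2$ be closed nonpositively curved manifolds, and suppose that $M_1$ is a graph manifold. If their geodesic flows are $C^0$ conjugate, then $M_1$ and $M_2$ are isometric.
\end{corollary}

Burns and Katok \cite{BK85} conjectured that the marked length spectrum determines a negatively curved metric on a closed manifold. Otal \cite{Ota90} and Croke \cite{Cro90} proved this for surfaces, and Croke, Fathi and Feldman \cite{CFF92} showed that nonpositive curvature is enough in that case. The problem of relaxing the curvature hypothesis in higher dimensions is recorded in the survey \cite{BM21}. There are also results for singular two-dimensional spaces, including surfaces with cone points \cite{Con18}, certain quotients of Fuchsian buildings \cite{CL19}, and surface amalgams \cite{Wu23}. In dimension at least three, rigidity holds in negative curvature when one of the metrics is locally symmetric \cite{Ham99,BCG95}, and it holds locally near nonpositively curved metrics with Anosov geodesic flow \cite{GL19}. Croke, Eberlein and Kleiner \cite{CEK96} proved that nonpositively curved manifolds of higher rank are determined by their geodesic flows. None of these results applies to a rank one manifold that contains flats. For such manifolds there is a coarse statement: equal length spectra force the orbit distances to differ by a bounded amount \cite{WXY24}.

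The closest earlier result is due to Croke \cite{Cro04}, who proved that two three-dimensional nonpositively curved graph manifolds with $C^0$ conjugate geodesic flows are isometric. A conjugacy always preserves the marked length spectrum. The converse holds in negative curvature, but its proof uses the Morse lemma, which fails for graph manifolds. Theorem \ref{main} removes both the assumption of a conjugacy and the restriction on the dimension. It is essential to use the closed geodesics that cross the gluing tori: Croke and Kleiner \cite{CK02} exhibit non-isometric metrics on a graph manifold for which all closed geodesics inside the pieces have the same lengths. We do not treat manifolds with hyperbolic parts, nor metrics that are only assumed to have no conjugate points.

Our strategy comes from Wu's paper \cite{Wu23} on surface amalgams. One completes each part of the space to a closed surface, applies the rigidity theorem for surfaces, and uses cross ratios to see that the resulting isometries fit together. A finite cover reduces the general case to a convenient base case. As in Otal's work \cite{Ota92}, the cross ratios are limits of differences of lengths. The new difficulty is that our closed surfaces are doubles of the bases of the pieces, and these do not sit inside the manifold, so their length spectra must be computed indirectly. We do this with a Legendre transform, which turns the equality of lengths into a functional equation on each gluing torus. The equation has only trivial solutions precisely because the fibers on the two sides of the torus are different. \\

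\noindent\textbf{Outline of the Paper.} Section \ref{prelim} collects the results we quote and describes the universal cover of a nonpositively curved graph manifold. In Section \ref{base}, we construct an isometry between the universal covers when the manifold is split. In Section \ref{general}, we make this isometry equivariant for an arbitrary graph manifold and deduce Theorem \ref{main} and Corollary \ref{conj}. The Appendix contains a proof of the structure result used in Section \ref{prelim}.

\section{Preliminaries}\label{prelim}

\subsection{Nonpositively Curved Manifolds}

A \textit{geometric action} will mean a free, properly discontinuous, cocompact action by isometries. We use the convexity of the distance function, the flat strip theorem and the flat torus theorem as in \cite[II.2 and II.7]{BH99}, together with the following two results.

\begin{theorem}[\cite{CFF92}]\label{cff}
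Suppose the fundamental group of a closed orientable surface of genus at least two acts geometrically on two Hadamard surfaces, with the same translation lengths. Then there is an equivariant isometry between the two surfaces.
\end{theorem}

\begin{theorem}[\cite{BH99}, II.6.15, and \cite{Ebe83}]\label{clifford}
Let $X=X'\times\R^d$ be a Hadamard manifold with Euclidean de Rham factor $\R^d$. The isometries of $X$ with bounded displacement are exactly the translations of the factor $\R^d$. If $\Gamma$ acts geometrically on $X$, then the elements of $\Gamma$ which are such translations form a lattice in $\R^d$.
\end{theorem}

An isometry that commutes with a cocompact group has bounded displacement, so the first statement applies to it.

\subsection{The Universal Cover of a Split Graph Manifold}

Let $M$ be a split graph manifold, let $\Gamma=\pi_1(M)$, and let $T$ be the Bass--Serre tree of the decomposition into pieces. The stabilizer $\Gamma_v$ of a vertex has center $Z_v\cong\Z^{n-2}$, and $G_v=\Gamma_v/Z_v$ is the fundamental group of the corresponding surface $\Sigma$. The stabilizer $\Gamma_e$ of an edge is isomorphic to $\Z^{n-1}$. Distinct edges $e,e'$ at $v$ satisfy $\Gamma_e\cap\Gamma_{e'}=Z_v$. We put
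$$V_e=\Gamma_e\otimes\R,\qquad F_v=Z_v\otimes\R.$$
If $e$ joins $v$ to $w$, then $F_v$ and $F_w$ are \textit{distinct} hyperplanes of $V_e$, by the second condition in Definition \ref{def:graph}.

The next statement goes back to Schroeder \cite{Sch86}; see also \cite{Leeb95,CK02}. The Appendix proves it in the form we need.

\begin{proposition}\label{blocks}
Suppose $\Gamma$ acts geometrically on a Hadamard manifold $X$. Then there is an equivariant family of disjoint, totally geodesic, flat hypersurfaces $W_e\subset X$ with the following properties.
\begin{enumerate}
\item $\Gamma_e$ acts on $W_e$ as a lattice of translations. The flats parallel to $W_e$ fill a slab $W_e\times[-\rho_e,\rho_e]$, with $\rho_e\geq0$, which meets no other $W_{e'}$.
\item The $W_e$ cut $X$ into closed convex sets $X_v$, and $W_e$ separates the $X_v$ as $e$ separates the vertices of $T$.
\item $X_v$ is a Riemannian product $Y_v\times F_v$, where $Y_v$ is a simply connected nonpositively curved surface with geodesic boundary. Each $W_e\subset X_v$ is the product of a boundary line with $F_v$.
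\item Each $\gamma\in\Gamma_v$ acts by an isometry of $Y_v$ and a translation $\tau(\gamma)$ of $F_v$. An element $z\in Z_v$ acts trivially on $Y_v$ and has $\tau(z)=z$, and $G_v$ acts geometrically on $Y_v$.
\end{enumerate}
\end{proposition}

We call $W_e$ a \textit{wall}, $X_v$ a \textit{block}, and $Y_v$ its \textit{base}. The spaces $V_e$ and $F_v$ carry the Euclidean norms that extend $\ell$, and $W_e$ is an affine space over $V_e$. We write $t_v:X_v\to F_v$ for the projection and $\mu(h)$ for the translation length of $h\in G_v$ on $Y_v$.

For each edge $e$ at a vertex $v$, choose a unit vector $\eps_{v,e}\in V_e$ orthogonal to $F_v$, in a $\Gamma$-equivariant way. Also choose an arbitrary origin $o_e\in W_e$. The \textit{$v$-coordinate} of $q\in W_e$ is $\ip{q-o_e}{\eps_{v,e}}$. The points with $v$-coordinate $y$ project to a single point $\eta_{v,e}(y)\in Y_v$, and $\eta_{v,e}$ parametrizes a boundary line by arc length. If $e$ joins $v$ to $w$, then $\eps_{v,e}$ and $\eps_{w,e}$ are linearly independent. Hence the $v$-coordinate and the $w$-coordinate of a point of $W_e$ can be prescribed independently.

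\begin{lemma}\label{smooth}
Attaching flat strips to the boundary lines of $Y_v$ gives a smooth Riemannian metric.
\end{lemma}

\begin{proof}
Let $e$ join $v$ to $w$, and write the metric near $W_e$ as $ds^2+g_s$, where $s$ is the signed distance to $W_e$. Let $y$ and $\tilde y$ be the $v$- and $w$-coordinates. Then $g_s=g_0+A(s,y)\,dy^2$ on the side of $X_v$, and $g_s=g_0+\tilde A(s,\tilde y)\,d\tilde y^2$ on the other side. The metric is smooth across $s=0$, and $dy^2$ and $d\tilde y^2$ are linearly independent. So $A$ vanishes to infinite order at $s=0$. The metric of $Y_v$ near $\eta_{v,e}$ is $ds^2+(1+A)\,dy^2$, and the lemma follows.
\end{proof}

\subsection{Busemann Functions on the Bases}

We call $h\in G_v$ \textit{nonperipheral} if it preserves no boundary line of $Y_v$. For such an $h$, let $B_h$ be a Busemann function on $Y_v$ centered at the attracting fixed point of $h$, so that $B_h(hx)=B_h(x)-\mu(h)$. We choose the additive constants so that $B_h+B_{h^{-1}}=0$ on an axis of $h$. By the flat strip theorem, the sum then vanishes on every line parallel to that axis.

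\begin{lemma}\label{busemann}
Let $h\in G_v$ be nonperipheral, and let $e\neq e'$ be edges at $v$.
\begin{enumerate}
\item There is a constant $C$ such that, for all $y,y'\in\R$,
$$B_h(\eta_{v,e}(y))\geq|y|-C\quad\text{and}\quad d(\eta_{v,e}(y),\eta_{v,e'}(y'))\geq|y|+|y'|-C.$$
\item For $x,x'\in Y_v$, we have $d(x,h^Nx')-N\mu(h)\to B_h(x)+B_{h^{-1}}(x')$ as $N\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surface $Y_v$ is Gromov hyperbolic, since the free group $G_v$ acts geometrically on it. The lines $\eta_{v,e}$, $\eta_{v,e'}$ and an axis of $h$ are axes of elements with no common nontrivial power, so their six endpoints are distinct. This gives (1).

For (2), let $o$ lie on an axis of $h$. The triangle inequality through $h^{\lfloor N/2\rfloor}o$ shows that the upper limit is at most $B_h(x)+B_{h^{-1}}(x')$. Conversely, let $x_N$ be the midpoint of $[x,h^Nx']$. Since Busemann functions are $1$-Lipschitz,
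$$d(x,h^Nx')\geq B_h(x)+B_{h^{-1}}(x')+N\mu(h)-(B_h+B_{h^{-1}})(x_N).$$
The segments $[x,h^Nx']$ stay a bounded distance from the axis. After translation by powers of $h$, they subconverge, with their midpoints, to lines parallel to the axis. As $B_h+B_{h^{-1}}$ is $h$-invariant, the last term tends to zero.
\end{proof}

By part (1), the following Legendre transforms are finite for $c,c'\in(-1,1)$, and the minima are attained on compact convex sets:
\begin{align*}
H_{v,e,h}(c)&=\min_{y}\big(B_h(\eta_{v,e}(y))+cy\big),\\
L_{v,e,e'}(c,c')&=\min_{y,y'}\big(d(\eta_{v,e}(y),\eta_{v,e'}(y'))+cy-c'y'\big).
\end{align*}
Both functions are concave, and hence continuous.

\section{The Base Case}\label{base}

This section is devoted to the following proposition:

\begin{proposition}\label{main1}
Let $\Gamma$ be the fundamental group of a split graph manifold. Suppose $\Gamma$ acts geometrically on Hadamard manifolds $X^1$ and $X^2$ with the same translation length function $\ell$. Then there is an isometry $\phi:X^1\to X^2$ which is equivariant under a finite-index subgroup of $\Gamma$.
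\end{proposition}

The proof has four parts. In Section \ref{sec:circuits}, we express limits of lengths of closed geodesics through the transforms $H$ and $L$. In Section \ref{sec:walls}, we use these limits to compare the Busemann functions of the two metrics along each wall. In Section \ref{sec:bases}, we recover the distances between boundary points of each base and apply Theorem \ref{cff} to its double. Finally, in Section \ref{sec:patch}, we slide the resulting isometries of blocks along their fibers until they agree on the walls.

A superscript $i=1,2$ will indicate the space $X^i$. Some of the data need no superscript. The norms on $V_e$ and $F_v$ are given by $\ell$. If $\gamma\in\Gamma_v$ has image $h\in G_v$ and $z\in Z_v$, then
$$\ell(\gamma z)^2=\mu(h)^2+|\tau(\gamma)+z|^2.$$
Varying $z$ shows that $\tau$ and $\mu$ are also the same for both actions. These are the geometric data of \cite{CK02}.

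For one edge $e$ in each $\Gamma$-orbit, choose an isometry $W^1_e\to W^2_e$ that commutes with $\Gamma_e$, and extend this choice equivariantly. We use these maps to regard $W^1_e$ and $W^2_e$ as one affine space $W_e$, with one origin $o_e$. The difference
$$\sigma_{v,e}=(t^2_v-t^1_v)|_{W_e}\in F_v$$
is then constant.

\subsection{Lengths of long closed geodesics}\label{sec:circuits}

A \textit{momentum} at $e$ is a vector $p\in V_e$ with $|p|<1$. It should be thought of as the tangential part of a unit vector crossing $W_e$, whose normal part is $r(p)=\sqrt{1-|p|^2}$. Relative to an endpoint $v$ of $e$, we write
\begin{equation}\label{decomp}
p=m+kc\,\eps_{v,e},\qquad m\in F_v,\quad k=\sqrt{1-|m|^2},\quad c\in(-1,1).
\end{equation}
Then $r(p)=k\sqrt{1-c^2}$. We call $m$ the \textit{fiber part} and $c$ the \textit{cosine} of $p$ at $v$.

\begin{definition}[Circuit]
A \textit{circuit} consists of the following data, with indices taken modulo $l$:
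\begin{enumerate}
\item a closed edge path in $T$, in which the edge $e_j$ leads from $v_{j-1}$ to $v_j$;
\item momenta $p_j$ at $e_j$ such that $p_j$ and $p_{j+1}$ have the same fiber part $m_j$ at $v_j$;
\item a declaration that each visit to a vertex $v_j$ is \textit{long} or \textit{short}. A long visit carries a nonperipheral \textit{label} $h_j\in G_{v_j}$. A short visit is allowed only if $e_j\neq e_{j+1}$.
\end{enumerate}
\end{definition}

Let $k_j=\sqrt{1-|m_j|^2}$, and let $c_j$ and $c'_j$ be the cosines of $p_j$ and $p_{j+1}$ at $v_j$. The \textit{cost} of the $j$th visit in $X^i$ is
$$C^i_j=\ip{m_j}{t^i_{v_j}(o_{e_{j+1}})-t^i_{v_j}(o_{e_j})}+k_j\cdot
\begin{cases}
H^i_{v_j,e_j,h_j}(c_j)+H^i_{v_j,e_{j+1},h_j^{-1}}(-c'_j)&\text{if it is long,}\\[2pt]
L^i_{v_j,e_j,e_{j+1}}(c_j,c'_j)&\text{if it is short.}
\end{cases}$$
We put $\Theta^i=\sum_jC^i_j$.

Given points $q_j\in W_{e_j}$, let $y_j$ and $y'_j$ be the $v_j$-coordinates of $q_j$ and $q_{j+1}$. The circuit is \textit{realized} in $X^i$ if the $q_j$ can be chosen so that $y_j$ and $y'_j$ attain the minima that occur in $C^i_j$ for every $j$, and so that at each short visit
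\begin{equation}\label{straight}
t^i_{v_j}(q_{j+1})-t^i_{v_j}(q_j)=d\big(\eta^i_{v_j,e_j}(y_j),\eta^i_{v_j,e_{j+1}}(y'_j)\big)\,\frac{m_j}{k_j}.
\end{equation}
A circuit with only long visits is realized in both spaces, because the two coordinates of each $q_j$ can be prescribed independently.

\begin{lemma}\label{circuit}
If a circuit is realized in $X^1$, then $\Theta^2\leq\Theta^1$. In particular, $\Theta^1=\Theta^2$ for every circuit with only long visits.
\end{lemma}

\begin{proof}
Let $N$ be a large integer. At a long visit, choose a lift $g_j\in\Gamma_{v_j}$ of $h_j^N$ with
$$\tau(g_j)=N\mu(h_j)\,m_j/k_j+O(1).$$
This is possible because $Z_v$ is a lattice in $F_v$. At a short visit, put $g_j=1$. Let $\gamma_N=g_1g_2\cdots g_l$ and
$$a_N=\ell(\gamma_N)-\sum_j\ell(g_j).$$
The sequence $a_N$ is the same for both spaces. It therefore suffices to show, in either space, that $\liminf a_N\geq\Theta$, and that $\limsup a_N\leq\Theta$ if the circuit is realized. We drop the superscripts.

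For large $N$ we have $g_je_{j+1}\neq e_j$ for all $j$. So the edges $e_1,\ g_1e_2,\ g_1g_2e_3,\dots,\gamma_Ne_1$ are consecutive edges of a line in $T$ along which $\gamma_N$ translates. An axis of $\gamma_N$ in $X$ crosses the corresponding walls in order, and so
\begin{equation}\label{length}
\ell(\gamma_N)=\min_{q_j\in W_{e_j}}\sum_jd(q_j,g_jq_{j+1})=\min_{q_j\in W_{e_j}}\sum_j\sqrt{D_j^2+|\Delta_j|^2}.
\end{equation}
Here $D_j$ is the distance in $Y_{v_j}$ between the projections of $q_j$ and $g_jq_{j+1}$, which is a convex function of $(y_j,y'_j)$, and $\Delta_j=t_{v_j}(q_{j+1})-t_{v_j}(q_j)+\tau(g_j)$. Since $(k_j,m_j)$ is a unit vector,
\begin{equation}\label{cs}
\sqrt{D_j^2+|\Delta_j|^2}\geq k_jD_j+\ip{m_j}{\Delta_j}.
\end{equation}
By \eqref{decomp},
\begin{align*}
\ip{p_j}{q_j-o_{e_j}}&=\ip{m_j}{t_{v_j}(q_j)-t_{v_j}(o_{e_j})}+k_jc_jy_j,\\
\ip{p_{j+1}}{q_{j+1}-o_{e_{j+1}}}&=\ip{m_j}{t_{v_j}(q_{j+1})-t_{v_j}(o_{e_{j+1}})}+k_jc'_jy'_j.
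\end{align*}
When we subtract these equations and sum over $j$, the left sides cancel. Hence the sum of the right sides of \eqref{cs} equals
\begin{equation}\label{separated}
\sum_j\Big(k_j\big(D_j+c_jy_j-c'_jy'_j\big)+\ip{m_j}{t_{v_j}(o_{e_{j+1}})-t_{v_j}(o_{e_j})}+\ip{m_j}{\tau(g_j)}\Big).
\end{equation}

Consider a long visit. The vector $(N\mu(h_j),\tau(g_j))$ has length $\ell(g_j)$ and stays a bounded distance from the ray through $(k_j,m_j)$. Therefore
$$k_jN\mu(h_j)+\ip{m_j}{\tau(g_j)}=\ell(g_j)+o(1).$$
By Lemma \ref{busemann}, the convex functions $D_j-N\mu(h_j)+c_jy_j-c'_jy'_j$ on $\R^2$ converge pointwise to a function that tends to $+\infty$ at infinity. So their minima converge to the minimum of the limit, which is $H_{v_j,e_j,h_j}(c_j)+H_{v_j,e_{j+1},h_j^{-1}}(-c'_j)$. Minimizing each term of \eqref{separated} now gives $\liminf a_N\geq\Theta$.

Suppose the circuit is realized, and insert the realizing points into \eqref{length}. At a short visit, \eqref{cs} is an equality by \eqref{straight}. At a long visit, it is an equality up to $o(1)$, because $(D_j,\Delta_j)$ tends to infinity within a bounded distance of the ray through $(k_j,m_j)$. The sum \eqref{separated} is $\Theta+\sum_j\ell(g_j)+o(1)$. Thus $\limsup a_N\leq\Theta$.
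\end{proof}

\subsection{The Busemann functions agree along the walls}\label{sec:walls}

Circuits that go back and forth across a single wall will give a functional equation. We solve it first.

\begin{lemma}\label{fe}
Let $\eps,\tilde\eps$ be linearly independent unit vectors in a Euclidean plane. For $p$ in the open unit disk, put
$$r=\sqrt{1-|p|^2},\qquad a=\ip p\eps,\qquad k=\sqrt{a^2+r^2},\qquad c=a/k,$$
and define $\tilde a,\tilde k,\tilde c$ in the same way from $\tilde\eps$. Let $f,\tilde f$ be continuous functions on $(-1,1)$ such that
$$\partial_\eps\partial_{\tilde\eps}\big(kf(c)+\tilde k\tilde f(\tilde c)\big)=0$$
in the sense of distributions. Then there is $\kappa\in\R$ such that $f(c)-\kappa\sqrt{1-c^2}$ and $\tilde f(c)+\kappa\sqrt{1-c^2}$ are linear combinations of $1$, $c$ and $|c|$.
\end{lemma}

\begin{proof}
Put $b=\ip\eps{\tilde\eps}$. From $k^2=1-|p|^2+a^2$ we get $\partial_\eps k=0$ and $\partial_{\tilde\eps}k=(ab-\tilde a)/k$. It follows that
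$$\partial_\eps c=\frac1k,\qquad \partial_{\tilde\eps}c=\frac{br^2+a\tilde a}{k^3}.$$
As $c$ is a submersion, the chain rule for distributions gives
$$\partial_{\tilde\eps}\partial_\eps\big(kf(c)\big)=\partial_{\tilde\eps}\big(f'(c)\big)=\frac{br^2+a\tilde a}{k^3}f''(c)=\frac{br^2+a\tilde a}{r^3}\,P,\qquad P=(1-c^2)^{3/2}f''(c).$$
The same formula holds for $\tilde f$, with the same factor in front of $\tilde P$.

The functions $x=a/r=c/\sqrt{1-c^2}$ and $\tilde x=\tilde a/r$ give a diffeomorphism from the disk to $\R^2$. In these coordinates the hypothesis reads
$$(b+x\tilde x)\big(P(x)+\tilde P(\tilde x)\big)=0.$$
For each $x\neq0$, there is an $\tilde x$ with $b+x\tilde x\neq0$. Near such a point $P(x)=-\tilde P(\tilde x)$, so both sides are constant. Hence $P$ is constant on each open half-line, and the same holds for $\tilde P$. Every open quadrant contains points with $b+x\tilde x\neq0$, so there is a single $\kappa$ with $P=-\kappa$ and $\tilde P=\kappa$ away from $0$. The second derivative of $\sqrt{1-c^2}$ is $-(1-c^2)^{-3/2}$. The two functions in the statement are thus affine on each side of $0$, and they are continuous.
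\end{proof}

\begin{lemma}\label{walls}
The identifications of the walls can be chosen so that the following holds. There are $\Gamma$-invariant constants $\kappa_{v,e}$, with $\kappa_{w,e}=-\kappa_{v,e}$ whenever $e$ joins $v$ to $w$, such that every long visit of a circuit satisfies
\begin{equation}\label{longcost}
C^2_j-C^1_j=\kappa_{v_j,e_j}\,r(p_j)+\kappa_{v_j,e_{j+1}}\,r(p_{j+1})+\ip{m_j}{\sigma_{v_j,e_{j+1}}-\sigma_{v_j,e_j}}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\delta_{v,e,h}=H^2_{v,e,h}-H^1_{v,e,h}$. For a momentum $p$ written as in \eqref{decomp}, put
$$E_{v,e,h}(p)=k\,\delta_{v,e,h}(c)-\ip m{\sigma_{v,e}}.$$
At a long visit we then have
\begin{equation}\label{entryexit}
C^2_j-C^1_j=E_{v_j,e_j,h_j}(p_j)+E_{v_j,e_{j+1},h_j^{-1}}(-p_{j+1}).
\end{equation}
All circuits in this proof have only long visits, so these terms add up to zero by Lemma \ref{circuit}.

\medskip\noindent\textbf{Step One: circuits on a single edge.} Let $e$ join $v$ to $w$, and write $\eps=\eps_{v,e}$ and $\tilde\eps=\eps_{w,e}$. Give every visit to $w$ a fixed label $g$. Group the terms of \eqref{entryexit} according to the crossings of $e$. A crossing from $w$ to $v$ with momentum $p$, followed by a visit with label $h$, contributes
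$$\Phi_h(p)=E_{v,e,h}(p)+E_{w,e,g^{-1}}(-p).$$
The circuit that crosses $e$ twice with momentum $p$ shows that a crossing from $v$ to $w$ with momentum $p$, preceded by a visit with label $h$, contributes $-\Phi_h(p)$.

Now cross $e$ four times, beginning in the direction of $v$, with momenta
$$p,\qquad p+s\eps,\qquad p+s\eps+\tilde s\tilde\eps,\qquad p+\tilde s\tilde\eps,$$
and give the two visits to $v$ the labels $h$ and $h'$. This is a circuit whenever the four vectors have length less than $1$, since $\eps\perp F_v$ and $\tilde\eps\perp F_w$. We obtain
\begin{equation}\label{square}
\Phi_h(p)-\Phi_h(p+s\eps)+\Phi_{h'}(p+s\eps+\tilde s\tilde\eps)-\Phi_{h'}(p+\tilde s\tilde\eps)=0.
\end{equation}
Taking $p=0$ and $\tilde s=0$ shows that $\delta_{v,e,h}-\delta_{v,e,h'}$ is constant. Taking $h=h'$ shows that $\partial_\eps\partial_{\tilde\eps}\Phi_h=0$. The terms of $\Phi_h$ that involve $\sigma$ are linear in $p$. So Lemma \ref{fe} applies in the plane spanned by $\eps$ and $\tilde\eps$, and gives
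$$\delta_{v,e,h}(c)=\kappa_{v,e}\sqrt{1-c^2}+\nu_{v,e}|c|+s_{v,e}\,c+\lambda_{v,e,h}.$$
Only the last coefficient depends on $h$. The same holds at $w$, with $\kappa_{w,e}=-\kappa_{v,e}$.

\medskip\noindent\textbf{Step Two: $\nu_{v,e}=0$.} Let $K^i_h$ be the interval on which $B^i_h\circ\eta^i_{v,e}$ attains its minimum. The right and left derivatives of $H^i_{v,e,h}$ at $0$ are the left and right endpoints of $K^i_h$. Hence, for every $h$,
$$2\nu_{v,e}=|K^1_h|-|K^2_h|.$$
At a point of $K^i_h$, the ray toward the attracting fixed point of $h$ is perpendicular to $\eta^i_{v,e}$. So elements with different attracting fixed points have disjoint intervals. The attracting fixed points of nonperipheral elements form infinitely many $G_v$-orbits; choose $h_1,h_2,\dots$ representing distinct ones. The intervals $K^i_{h_1},K^i_{h_2},\dots$ and their translates under the stabilizer of the boundary line are pairwise disjoint. They therefore embed disjointly in a circle, and their lengths tend to zero for both $i$. Thus $\nu_{v,e}=0$.

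\medskip\noindent\textbf{Step Three: we may assume $s_{v,e}=0$.} The numbers $\kappa_{v,e}$ and $s_{v,e}$ do not depend on the origin $o_e$ or on the normalization of the Busemann functions, so they are $\Gamma$-invariant. Composing the identification $W^1_e\to W^2_e$ with the translation by $\zeta\in V_e$ subtracts $\ip\zeta{\eps_{v,e}}$ from $s_{v,e}$ and $\ip\zeta{\eps_{w,e}}$ from $s_{w,e}$. We can choose $\zeta$ so that both become zero. Do this for one edge in each orbit and extend equivariantly. With the new identifications, and the corresponding new $\sigma_{v,e}$,
$$E_{v,e,h}(p)=\kappa_{v,e}\,r(p)+\lambda_{v,e,h}\,k-\ip m{\sigma_{v,e}}.$$

\medskip\noindent\textbf{Step Four: the constant terms.} Put $\Lambda_v(e,e';h)=\lambda_{v,e,h}+\lambda_{v,e',h^{-1}}$. By \eqref{entryexit}, it remains to show that these numbers vanish. In the sum over any circuit, the terms involving $\kappa$ cancel at each crossing.

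First cross $e$ twice with momentum $s\,\eps_{v,e}$. This gives
$$\Lambda_v(e,e;h)+\tilde k(s)\,\Lambda_w(e,e;g)=0,$$
where $\tilde k(s)$ is the value of $k$ at $w$. The function $\tilde k$ is not constant, since $\eps_{v,e}$ is not orthogonal to $F_w$. So both numbers vanish.

Next, let $e'\neq e$ be another edge at $v$, and consider the circuit with edges $e,e',e',e$ and zero momenta. Give the label $h$ to the visit to $v$ from $e$ to $e'$, and the label $h^{-1}$ to the return visit. By the previous paragraph, the other two visits contribute no constant terms. Therefore
$$0=\Lambda_v(e,e';h)+\Lambda_v(e',e;h^{-1})=2\Lambda_v(e,e';h).\qedhere$$
\end{proof}

From now on we use the identifications given by Lemma \ref{walls}.

\subsection{The bases are isometric}\label{sec:bases}

Long visits only see rays in $Y_v$ that stay in the base forever, and these need not cover it. To see the whole base, we show that every segment between two boundary lines occurs as a short visit of a realized circuit.

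\begin{lemma}\label{short}
For distinct edges $e,e'$ at $v$ and all $c,c'\in(-1,1)$,
$$L^2_{v,e,e'}(c,c')-L^1_{v,e,e'}(c,c')=\kappa_{v,e}\sqrt{1-c^2}+\kappa_{v,e'}\sqrt{1-c'^2}.$$
\end{lemma}

\begin{proof}
Let $w$ and $w'$ be the other endpoints of $e$ and $e'$. Neither $\eps_{w,e}$ nor $\eps_{w',e'}$ is orthogonal to $F_v$. So there is a unit vector $\xi\in F_v$ for which $\alpha=\ip\xi{\eps_{w,e}}$ and $\alpha'=\ip\xi{\eps_{w',e'}}$ are both nonzero. For $\theta\in(-\frac\pi2,\frac\pi2)$, put
$$p=\sin\theta\,\xi+c\cos\theta\,\eps_{v,e},\qquad p'=\sin\theta\,\xi+c'\cos\theta\,\eps_{v,e'}.$$
At $v$, these momenta have fiber part $m=\sin\theta\,\xi$ and cosines $c$ and $c'$, and $k=\cos\theta$. Consider the circuit $w,v,w',v,w$ with momenta $p,p',p',p$. Declare the first visit to $v$ short and the other three visits long, with fixed labels; let $g$ and $g'$ be the labels at $w$ and $w'$.

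We claim that this circuit is realized in $X^1$ for some $\theta$. Let $(y,y')$ attain the minimum $L^1_{v,e,e'}(c,c')$, and let $D>0$ be the distance between the corresponding points of $Y^1_v$. Choose $q\in W_e$ and $q'\in W_{e'}$ with $v$-coordinates $y$ and $y'$ and with $t^1_v(q)=t^1_v(q')$. We look for the endpoints of the short visit in the form $q+s\xi$ and $q'+s'\xi$. Then \eqref{straight} becomes
$$s'-s=D\tan\theta.$$

There are two more conditions. Let $c_w$ be the cosine of $p$ at $w$, and let $c_{w'}$ be the cosine of $p'$ at $w'$. The $w$-coordinate of $q+s\xi$ must minimize the function
$$x\mapsto B^1_{g^{-1}}(\eta^1_{w,e}(x))-c_wx,$$
and the $w'$-coordinate of $q'+s'\xi$ must minimize the function
$$x\mapsto B^1_{g'}(\eta^1_{w',e'}(x))+c_{w'}x.$$
These coordinates are affine functions of $s$ and $s'$ with slopes $\alpha$ and $\alpha'$. So the two conditions say that $s\in A(\theta)$ and $s'\in A'(\theta)$, where $A(\theta)$ and $A'(\theta)$ are nonempty compact intervals that depend upper semicontinuously on $\theta$. The remaining two crossings lie between long visits and impose no further constraint.

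As $\theta\to\frac\pi2$, we have $p,p'\to\xi$, so $\alpha c_w$ and $\alpha'c_{w'}$ are eventually positive. The minimizers of the first function above are nondecreasing in $c_w$, and those of the second are nonincreasing in $c_{w'}$. Comparing with the minimizers for cosine $0$, we see that $A(\theta)$ stays bounded below and $A'(\theta)$ stays bounded above. Thus the interval
$$A'(\theta)-A(\theta)-D\tan\theta$$
lies in $(-\infty,0)$ for $\theta$ near $\frac\pi2$. In the same way, it lies in $(0,\infty)$ for $\theta$ near $-\frac\pi2$. Each of these two inclusions is an open condition on $\theta$, so the interval contains $0$ for some $\theta$. This proves the claim.

For this $\theta$, Lemma \ref{circuit} gives $\Theta^2-\Theta^1\leq0$. We compute the left side with \eqref{longcost}. The terms involving $\sigma$ cancel between the two visits to $v$. The three long visits contribute
$$(2\kappa_{w,e}+\kappa_{v,e})\,r(p)+(2\kappa_{w',e'}+\kappa_{v,e'})\,r(p')$$
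in addition. Hence
$$k\,\big(L^2_{v,e,e'}-L^1_{v,e,e'}\big)(c,c')-\kappa_{v,e}\,r(p)-\kappa_{v,e'}\,r(p')\leq0.$$
Dividing by $k$ gives one inequality of the lemma. Exchanging $X^1$ and $X^2$ changes the signs of the constants $\kappa$ and gives the other.
\end{proof}

\begin{lemma}\label{bases}
For each vertex $v$, there is a unique isometry $\psi_v:Y^1_v\to Y^2_v$ such that $\psi_v\circ\eta^1_{v,e}=\eta^2_{v,e}$ for all edges $e$ at $v$.
\end{lemma}

\begin{proof}
Uniqueness holds because an isometry is determined by its restriction to one boundary line. For existence, fix $R>\max|\kappa_{v,e}|$, the maximum being over the finitely many orbits. Along each boundary line, attach a flat strip of width $R+\kappa_{v,e}$ to $Y^1_v$ and a flat strip of width $R$ to $Y^2_v$. The resulting surfaces $\widehat Y^1$ and $\widehat Y^2$ are smooth by Lemma \ref{smooth}, and $G_v$ acts geometrically on them. Let $\widehat\eta^i_e(y)$ be the new boundary point opposite $\eta^i_{v,e}(y)$. The correspondence $\widehat\eta^1_e(y)\mapsto\widehat\eta^2_e(y)$ is $G_v$-equivariant, because the identifications of the walls are equivariant.

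A segment between two different boundary lines crosses both of their strips. For a strip of width $b$, we have
$$\min_y\Big(\sqrt{b^2+(y-x)^2}+cy\Big)=b\sqrt{1-c^2}+cx.$$
So attaching strips of widths $b$ and $b'$ adds $b\sqrt{1-c^2}+b'\sqrt{1-c'^2}$ to $L(c,c')$. By Lemma \ref{short}, the two functions $d(\widehat\eta^i_e(y),\widehat\eta^i_{e'}(y'))$ have the same Legendre transform on $(-1,1)^2$. They are convex, bounded below and $1$-Lipschitz in each variable, so each is the supremum of its affine minorants with slope in that open square. Therefore
\begin{equation}\label{bdist}
d\big(\widehat\eta^1_e(y),\widehat\eta^1_{e'}(y')\big)=d\big(\widehat\eta^2_e(y),\widehat\eta^2_{e'}(y')\big)\qquad(e\neq e').
\end{equation}

Let $S^i$ be the universal cover of the double of $\widehat Y^i/G_v$. It is a smooth Hadamard surface, tiled by copies of $\widehat Y^i$. The group generated by $G_v$ and the reflections in the boundary lines of $\widehat Y^i$ is
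$$\Pi=\Big(\mathop{\ast}_{e\ni v}\Z/2\Big)\rtimes G_v$$
for both values of $i$. Its subgroup $\Pi_0$ of words with an even number of reflections is the fundamental group of the double.

An element of $\Pi_0$ that preserves a tile is conjugate in $\Pi$ to some $h\in G_v$, and has translation length $\mu(h)$ on both surfaces. Any other element translates along a line in the tree dual to the tiling. As in \eqref{length}, its translation length is the minimum of a cyclic sum of distances between points on different boundary lines of a tile. By \eqref{bdist}, this is also the same on both surfaces. Theorem \ref{cff} now gives a $\Pi_0$-equivariant isometry $\psi:S^1\to S^2$.

The surface $S^1$ has no Euclidean factor, so $\psi$ is unique by Theorem \ref{clifford}. Since $\Pi_0$ is normal in $\Pi$, it follows that $\psi$ is $\Pi$-equivariant. Hence $\psi$ matches the fixed lines of the reflections and carries $\widehat Y^1$ to $\widehat Y^2$. It commutes with the stabilizer of each boundary line, so $\psi(\widehat\eta^1_e(y))=\widehat\eta^2_e(y+y_e)$ for some constants $y_e$. By \eqref{bdist}, the proper function $d(\widehat\eta^2_e(y),\widehat\eta^2_{e'}(y'))$ is invariant under translation by $(y_e,y_{e'})$. So every $y_e$ is zero.

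It remains to remove the strips. By Proposition \ref{blocks}, the lines parallel to $\widehat\eta^i_e$ fill a strip of width $R+\kappa_{v,e}+\rho^1_e$ in $\widehat Y^1$ and of width $R+\rho^2_e$ in $\widehat Y^2$. Since $\psi$ is an isometry, $\kappa_{v,e}=\rho^2_e-\rho^1_e$. The same argument at the other endpoint $w$ of $e$ gives $\kappa_{w,e}=\rho^2_e-\rho^1_e$. But $\kappa_{w,e}=-\kappa_{v,e}$, so $\kappa_{v,e}=0$. Thus $\psi$ restricts to the required isometry $\psi_v$.
\end{proof}

\subsection{Proof of Proposition \ref{main1}}\label{sec:patch}

For any choice of vectors $u_v\in F_v$, we obtain isometries of blocks
$$\phi_v:X^1_v\to X^2_v,\qquad \phi_v(x,t)=(\psi_v(x),t+u_v).$$
On a wall $W_e$, the map $\phi_v$ is the translation by $u_v-\sigma_{v,e}$. The next lemma says that these translations can be made to agree.

\begin{lemma}\label{twist}
There are $u_v\in F_v$ such that $u_v-\sigma_{v,e}=u_w-\sigma_{w,e}$ whenever $e$ joins $v$ to $w$.
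\end{lemma}

\begin{proof}
For an edge $e$ oriented from $v$ to $w$, put $\omega_e=\sigma_{v,e}-\sigma_{w,e}\in V_e$. We must solve the equations $u_v-u_w=\omega_e$. Summing \eqref{longcost} over a circuit with only long visits gives
\begin{equation}\label{null}
\sum_j\ip{p_j}{\omega_{e_j}}=0,
\end{equation}
where each edge is oriented in the direction of travel. By scaling, this holds without the restriction $|p_j|<1$.

Let $T_0$ be a finite subtree of $T$, with its edges oriented away from a root. By linear algebra, the equations have a solution on $T_0$ provided that $\sum_e\ip{P_e}{\omega_e}=0$ for every family $P_e\in V_e$ with the following property: at each vertex, the fiber parts of the $P_e$ on the outgoing edges add up to the fiber part on the incoming edge, or to zero at the root.

Given such a family, walk once around $T_0$, starting at the root with fiber part $0$. When descending an edge $e$ from $v$, use the current fiber part $m\in F_v\subset V_e$ as the momentum. When returning along $e$, use the momentum $m-P_e$. We claim that the fiber parts match at every visit during this trip. Indeed, by induction, the trips below the lower endpoint $w$ of $e$ decrease the fiber part at $w$ by the sum of the fiber parts of the outgoing vectors, and this sum is the fiber part of $P_e$ at $w$. The trip along $e$ in turn decreases the fiber part at $v$ by that of $P_e$, which completes the induction. At the root, the walk ends with fiber part $0$. So \eqref{null} applies, and the two crossings of $e$ contribute $\ip{P_e}{\omega_e}$. This gives the required identity.

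Finally, exhaust $T$ by finite subtrees. The solution sets are nonempty finite-dimensional affine spaces. Their images under restriction to a fixed subtree form a decreasing sequence of nonempty affine spaces, which stabilizes. Solutions in the stable images extend step by step to a solution on $T$.
\end{proof}

With this choice of the $u_v$, the maps $\phi_v$ patch together to a bijection $\phi:X^1\to X^2$. It preserves the lengths of paths, so it is an isometry. It commutes with each $\Gamma_e$, since it does so on $W_e$ and $\Gamma_e$ preserves the two sides of $W_e$.

By the uniqueness in Lemma \ref{bases}, the family $(\psi_v)$ is $\Gamma$-equivariant. So for each $\gamma\in\Gamma$, the isometry $\phi^{-1}\gamma\phi\gamma^{-1}$ of $X^1$ translates every block along its fiber. Its displacement is constant on each block, and hence constant. By Theorem \ref{clifford}, it is a translation $U_\gamma$ of the Euclidean factor of $X^1=X'\times\R^d$. If $d=0$, we conclude that $\phi$ is $\Gamma$-equivariant.

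In general, let $Q\subset\Gamma$ be the lattice of translations of $\R^d$ given by Theorem \ref{clifford}. No two walls are at finite Hausdorff distance from each other, so $Q$ preserves every wall and therefore commutes with $\phi$. The linear parts of the action of $\Gamma$ on $\R^d$ preserve $Q$, so a finite-index subgroup $\Gamma_1$ acts on $\R^d$ by translations. Let $\gamma\in\Gamma_1$ translate $\R^d$ by $b$. For $z\in Q$, the isometries $\gamma z$ and $\phi^{-1}\gamma z\phi=U_\gamma\gamma z$ of $X^1$ have the same translation length and act in the same way on $X'$. Thus
$$|b+z|=|b+z+U_\gamma|\qquad\text{for all }z\in Q,$$
which forces $U_\gamma=0$. So $\phi$ is $\Gamma_1$-equivariant. \qed

\section{The General Case}\label{general}

An arbitrary graph manifold reduces to the base case through a finite cover. To return from the cover, we use the following lemma.

\begin{lemma}\label{descent}
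Suppose a group $G$ acts geometrically on Hadamard manifolds $X^1$ and $X^2$. If some isometry $X^1\to X^2$ is equivariant under a finite-index subgroup of $G$, then some isometry $X^1\to X^2$ is $G$-equivariant.
\end{lemma}

\begin{proof}
We may assume that the finite-index subgroup $\Gamma_1$ is normal. Let $\mathcal A$ be the set of $\Gamma_1$-equivariant isometries $X^1\to X^2$. Two of them differ by an isometry of $X^1$ that commutes with $\Gamma_1$. By Theorem \ref{clifford}, such isometries form a vector space of translations of the Euclidean factor, so $\mathcal A$ is a finite-dimensional affine space. The finite group $G/\Gamma_1$ acts affinely on $\mathcal A$ by $\phi\mapsto\gamma\phi\gamma^{-1}$. The barycenter of an orbit is a fixed point.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Identify $\pi_1(M_1)$ and $\pi_1(M_2)$ with one group $G$ by the given isomorphism. Then $G$ acts geometrically on the universal covers $X^1$ and $X^2$ with the same translation lengths. By Definition \ref{def:graph}, a finite-index subgroup of $G$ is the fundamental group of a split graph manifold. Proposition \ref{main1} gives an isometry $X^1\to X^2$ that is equivariant under a further finite-index subgroup, and Lemma \ref{descent} gives one that is $G$-equivariant. It descends to an isometry $M_1\to M_2$ inducing the given isomorphism. \qed

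\subsection{Proof of Corollary \ref{conj}}

A conjugacy is a homeomorphism between the unit tangent bundles, so $M_2$ also has dimension $n\geq3$. The fibers of these bundles are simply connected, so the conjugacy induces an isomorphism $\pi_1(M_1)\to\pi_1(M_2)$. It sends each closed geodesic to a closed geodesic of the same length in the corresponding free homotopy class. In nonpositive curvature, every closed geodesic is shortest in its class. So the isomorphism preserves the marked length spectrum, and Theorem \ref{main} applies. \qed

\section{Appendix}

We give a proof of Proposition \ref{blocks} for completeness. Let $\widetilde M$ be the universal cover of the split graph manifold $M$, with any lifted Riemannian metric, and let $\widetilde W_e\subset\widetilde M$ be the lifts of the gluing tori. Since $M$ and $X/\Gamma$ are closed aspherical manifolds with the same fundamental group, $X$ has dimension $n$. There is also a continuous equivariant map $f:X\to\widetilde M$, and it is a quasi-isometry.

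\subsection{The walls}

By the flat torus theorem, $\Gamma_e$ acts as a lattice of translations on some flat hypersurface $W_e\subset X$. For now, let $W_e$ be any such flat. For large $R$, the set $f^{-1}(\widetilde W_e)$ lies in the $R$-neighborhood of $W_e$. The complement of this neighborhood has two components, and $f$ maps each of them into one side of $\widetilde W_e$. Both sides contain points arbitrarily far from $\widetilde W_e$, and $f$ is coarsely surjective, so the two components go to different sides. This matches the two half-spaces bounded by $W_e$ with the two sides of $e$ in $T$. In particular, $\Gamma_e$ preserves each half-space.

Let $e'\neq e$, and let $\mathcal H$ be the closed half-space of $W_e$ on the side of $e'$. Then $W_{e'}$ lies in a bounded neighborhood of $\mathcal H$. It does not lie in a bounded neighborhood of $W_e$, because $\Gamma_e\cap\Gamma_{e'}$ has rank at most $n-2$. So $W_{e'}$ meets $\mathcal H$. The convex function $d(\cdot,\mathcal H)$ is bounded on the flat $W_{e'}$, hence constant, hence zero. Thus $W_{e'}\subset\mathcal H$. If $W_{e'}$ met $W_e$, the two totally geodesic hypersurfaces would be tangent and would coincide. So they are disjoint.

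The flats parallel to $W_e$ fill a product $W_e\times I$, where $I$ is a closed interval. The group $\Gamma_e$ acts trivially on $I$, so the previous paragraph applies to every one of these flats. Both sides of $e$ contain other edges, and hence $I$ is bounded. We now take $W_e$ to be the middle flat. This choice is equivariant, and the resulting family is locally finite because it has finitely many orbits, each with compact image in $X/\Gamma$. This proves (1). It also proves (2), with $X_v$ the intersection of the half-spaces on the side of $v$.

\subsection{The blocks}

The group $\Gamma_v$ acts cocompactly on $X_v$. Let $z\in Z_v$. The displacement function of $z$ is convex and $\Gamma_v$-invariant, so it is bounded on $X_v$. It takes its minimum value $\ell(z)$ on every wall of $X_v$. Each point of $X_v$ lies on a geodesic in $X_v$ that starts on a wall and either ends on a wall or is a ray. In both cases, convexity shows that the displacement equals $\ell(z)$ along the whole geodesic.

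So $X_v$ lies in the minimal set of $Z_v$. By the flat torus theorem, this set is a product with $F_v$, on which the centralizer $\Gamma_v$ acts by product isometries that translate $F_v$. Each wall of $X_v$ is a union of $F_v$-fibers, and hence so is $X_v$. This gives the splitting $X_v=Y_v\times F_v$. It is smooth up to the boundary, since the fibers are spanned by the vector fields $x\mapsto\exp_x^{-1}(zx)$, which are smooth on $X$ and parallel on $X_v$. Finally, $G_v$ acts properly and cocompactly on $Y_v$, and it acts freely because it is torsion-free. This proves (3) and (4). \qed

\end{document}
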